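\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}{Question}

\newcommand{\cato}{\operatorname{CAT}(0)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{\Large The CAT(0) free-by-cyclic groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which polynomially-growing automorphisms of free groups have CAT(0) mapping tori. The criterion is a finite system of linear equations and inequalities, read off from the linear edges of a train track map. If the system is solvable, the mapping torus itself, and not merely a subgroup of finite index, acts freely and cocompactly on a CAT(0) complex of dimension at most three. This dimension is optimal. If the system is not solvable, no subgroup of finite index embeds in a CAT(0) group.
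\end{abstract}

Here are three linearly-growing automorphisms of the free group with basis $a,b,c$.
\[
\Theta\begin{dcases}a\mapsto a\\ b\mapsto ba\\ c\mapsto cabab^{-1}\end{dcases}\qquad
\Phi\begin{dcases}a\mapsto a\\ b\mapsto ba\\ c\mapsto ca^2bab^{-1}\end{dcases}\qquad
\Psi\begin{dcases}a\mapsto a\\ b\mapsto ba\\ c\mapsto caba^2b^{-1}\end{dcases}
\]
The mapping torus of $\Phi$ is a $\cato$ group. Those of $\Theta$ and $\Psi$, like Gersten's group \cite{Ger}, embed in no $\cato$ group.

Lyman \cite{Lym} proved that a polynomially-growing automorphism which is symmetric or palindromic has a power whose mapping torus is $\cato$. We replace the symmetry hypothesis by a condition that is necessary as well as sufficient, and we remove the power.

\begin{THM}\label{main}
Let $\phi\in\operatorname{Out}(F_n)$ be polynomially-growing, with mapping torus $G$, and let $f$ be a normal form for a positive power of $\phi$. The following are equivalent.
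\begin{enumerate}
\item $G$ acts freely and cocompactly on a piecewise Euclidean $\cato$ complex of dimension at most $3$.
\item $G$ is a $\cato$ group.
\item A finite-index subgroup of $G$ acts properly by semi-simple isometries on a $\cato$ space.
\item The system \eqref{system} associated to $f$ has a solution.
\end{enumerate}
The number $3$ cannot be replaced by $2$.
\end{THM}

\begin{COR}\label{consequences}
Let $\phi$ and $G$ be as above.
\begin{enumerate}
\item[(a)] There is an algorithm that decides from $\phi$ whether $G$ is $\cato$.
\item[(b)] If a finite-index subgroup of $G$ embeds in a $\cato$ group, for instance if $G$ is virtually special, then $G$ is $\cato$.
\item[(c)] $G$ is $\cato$ if and only if its linear pieces are. In particular, if $n=3$ and $\phi$ grows faster than linearly, then $G$ is $\cato$.
\end{enumerate}
\end{COR}

\begin{COR}\label{symmetric}
Every polynomially-growing symmetric or palindromic automorphism of $F_n$ has a $\cato$ mapping torus.
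\end{COR}

We now explain the terms. \emph{Polynomially-growing} means that under iteration the length of each conjugacy class is bounded by a polynomial. A \emph{symmetric} automorphism takes each element of a basis to a conjugate of a basis element, and a \emph{palindromic} one takes each to a palindrome centered on a basis element. A \emph{normal form} for an outer automorphism is a representative $f\colon\Gamma\to\Gamma$ on a finite graph, with ordered and oriented edges, that has the following properties.
\begin{enumerate}
\item[(N1)] The vertices are fixed, and $f(E)=Eu_E$ for each edge $E$, where $u_E$ is a closed path in earlier edges. If $u_E$ is trivial, $E$ is \emph{fixed}.
\item[(N2)] Certain edges, called \emph{linear}, have $u_E=w_E^{d_E}$ with $d_E\ne0$. Here the \emph{twistor} $w_E$ is a nontrivial root-free loop, and is a product of earlier fixed edges and of loops $E'w_{E'}^j\bar E'$ with $E'$ an earlier linear edge. If the twistors of distinct linear edges $E,E'$ are conjugate up to inversion, then $w_E=w_{E'}$ and $d_E\neq d_{E'}$.
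\item[(N3)] Every periodic conjugacy class is carried by the subgraph $\Gamma_1$ formed by the vertices and the fixed and linear edges.
\end{enumerate}
By work of Feighn and Handel, a polynomially-growing $\phi$ always has a power with a normal form; see Section~\ref{traintracks}. The \emph{linear pieces} of $G$ are the normalizers $G_\Delta=N_G(\pi_1\Delta)$, where $\Delta$ is a noncontractible component of $\Gamma_1$.

Form a graph $\Sigma$ from $\Gamma_1$ by replacing each linear edge $E$ with a loop $\lambda_E$ at its initial vertex. We think of $\lambda_E$ as $Ew_E\bar E$, so by (N2) each twistor is a loop in $\Sigma$. The unknowns of our system are a class $\tau\in H^1(\Sigma;\R)$, a locally constant function $\kappa\colon\Sigma\to\R$, and a real number $A_w$ for each twistor $w$. For each linear edge $E$ from $v$ to $v'$, with $f(E)=Ew^d$, we require
\begin{equation}\label{system}
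\tau(\lambda_E)=\tau(w)+2dA_w,\qquad
\kappa(v)=\kappa(v')+d\,\tau(w)+d^2A_w,\qquad A_w>0.\tag{$*$}
\end{equation}

All earlier criteria known to us concern special families. Every $F_2$-by-$\Z$ group is $\cato$ \cite{BK}. Samuelson \cite{Sam} treated many triangular automorphisms, and Wu and Ye \cite{WY} treated one-vertex tubular groups. The closest work is that of Delage \cite{Del}. He corrected a statement of Samuelson, settled the automorphisms $a\mapsto a$, $b\mapsto b$, $c\mapsto cw(a,b)$, and gave further examples and non-examples in rank three. He identified passage to finite index as an obstacle to a complete solution. He also announced a sequel treating a class that contains the triangular automorphisms of $F_3$. We have not seen that sequel, and it may overlap with special cases of Theorem~\ref{main}.

The system \eqref{system} is an analogue of the equations of Buyalo and Kobelskii for graph manifolds \cite{BuK}. The implication from (3) to (2) is an analogue of a theorem of Kapovich and Leeb \cite{KL}.

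We do not settle the case of exponential growth. Hyperbolic free-by-cyclic groups are $\cato$ by Hagen and Wise \cite{HW}. In general, an exponentially-growing mapping torus is hyperbolic relative to polynomially-growing ones \cite{GL,DL}, and by Corollary~\ref{consequences} these must be $\cato$ if the whole group is.

\begin{quest}
Is a free-by-cyclic group $\cato$ whenever its polynomially-growing sub-mapping tori are?
\end{quest}

Brady and Soroko \cite{BS} ask whether being $\cato$ and being virtually special are equivalent for free-by-cyclic groups. Corollary~\ref{consequences} gives one implication in polynomial growth and leaves the other.

\begin{quest}
If \eqref{system} has a solution, is $G$ virtually special?
\end{quest}

Like those of Samuelson, Lyman and Delage, our complexes are trees of spaces, and the difficulty is to match translation lengths. We show that the length of an element which lies in no flat can be reduced at will, provided its axis turns through an angle greater than $\pi$ somewhere. The main work is to build complexes in which such turns exist, so that the process can be repeated. The ideas of spending excess angle on thin triangles to separate geodesics, and of changing lengths by attaching annuli, come from Brown's work on negatively curved $2$-complexes \cite{Bro}. The freedom to prescribe lengths in the base of a product piece goes back to Leeb \cite{Leeb}.

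Section~\ref{examples} solves \eqref{system} in examples, shows that dimension three is needed, and develops the geometric tools. Section~\ref{proof} contains the proofs of the results above.

\section{Examples and the Construction}\label{examples}

We write $\ell(g)$ for translation length. In a mapping torus, $t$ is the stable letter, acting on the free group by $x\mapsto txt^{-1}$.

\subsection{Solving the System}

When $\Gamma$ is a rose, $\kappa$ is constant and \eqref{system} becomes
\[
\tau(w)=-dA_w,\qquad \tau(\lambda_E)=dA_w,\qquad A_w>0 .
\]
Gersten's automorphism $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$ asks for $\tau(a)=-A_a=-2A_a$, which is impossible. For $a\mapsto a$, $b\mapsto b$, $c\mapsto cw^d$ with $w\in\langle a,b\rangle$ and $w^d\ne1$, there is a solution exactly when $w$ is nonzero in homology. This recovers Delage's result.

Next take $a\mapsto a$, $b\mapsto ba^m$, $c\mapsto cw$. Assume that $m\ne0$ and that $w\in\langle a,bab^{-1}\rangle$ is root-free and not conjugate in $F_3$ to $a^{\pm1}$. Let $p$ and $q$ be the exponent sums of $w$ in $a$ and $bab^{-1}$. The edge $b$ gives $\tau(a)=-mA_a$ and $\tau(\lambda_b)=mA_a$, so the edge $c$ gives $A_w=m(p-q)A_a$. The mapping torus is therefore $\cato$ if and only if $m(p-q)>0$. This accounts for $\Theta$, $\Phi$ and $\Psi$.

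\subsection{An Example of Dimension Three}\label{dimension}

Consider the automorphism of $F_6$ that fixes two basis elements $a,b$ and acts on the other four by
\[
x_w\mapsto x_ww,\qquad w\in\{a,\ b,\ ab,\ ab^{-1}\}.
\]
Taking $\tau(a)=-2$ and $\tau(b)=-1$ solves \eqref{system}.

Suppose that the mapping torus acts geometrically on a $\cato$ $2$-complex, scaled so that $\ell(t)=1$. Then $\operatorname{Min}(t)=Y\times\R$, where $Y$ has geometric dimension at most one and so is an $\R$-tree \cite{Kle}. For $1\ne w\in\langle a,b\rangle$, let $y(w)>0$ be its translation length on $Y$, and let $-s(w)$ be its translation on $\R$. Thus $s$ is a homomorphism. For our four words, $wt$ is conjugate to $t$, so
\[
y(w)^2=P(s(w)),\qquad\text{where }P(s)=s(2-s).
\]
In particular $0<s(w)<2$. Now $P(2-s)=P(s)$, and $P(s+s')<P(s)+P(s')$ for positive $s,s'$. Apply this inequality to the pairs $s(a),s(b)$ and $2-s(a),s(b)$. It shows that both $y(ab)$ and $y(ab^{-1})$ are less than $y(a)+y(b)$. This is impossible for hyperbolic isometries $a,b$ of an $\R$-tree \cite[\S1]{CM}.

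\subsection{Slack Turns}

A \emph{complex} is a piecewise Euclidean polyhedral complex with finitely many shapes of cells. A \emph{turn} is an unordered pair of directions at a point. Its \emph{size} is the distance between them in the path metric of the link, which may exceed $\pi$ or be infinite. A polygonal path in a $\cato$ complex is geodesic if and only if all its turns have size at least $\pi$.

A turn is \emph{slack} if its size exceeds $\pi$. A line with a slack turn bounds no flat strip, so it is parallel to no other line. Thus if an axis of $g$ has a slack turn, it is the only axis of each nontrivial power of $g$.

For the rest of this section, a group $K$, possibly with torsion, acts geometrically on a $\cato$ complex $X$. All choices are made equivariantly. A line is \emph{periodic} if its stabilizer acts cocompactly on it, and a \emph{system} is a finite union of orbits of periodic lines. Distinct lines of a system have uniformly bounded overlap. Indeed, there are finitely many orbits of intersecting pairs, and by properness two periodic lines that share a ray are equal.

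Let $\gamma$ be a periodic line which is an edge path, and let $R$ be large. The \emph{fan} of radius $R$ on $\gamma$ is a union of isosceles triangles with legs of length $R$. There is one triangle on each edge of $\gamma$, and consecutive triangles share a leg. The fan has an apex $o_\gamma$ and polar coordinates $(\rho,\theta)$ with $\theta\in\R$. Its angles at the vertices of $\gamma$ are less than $\pi$ and tend to $\pi$ as $R\to\infty$.

\begin{lem}\label{attach}
Let $\mathcal T$ and $\mathcal U$ be disjoint finite unions of orbits of turns at vertices. Suppose that those in $\mathcal T$ are slack and those in $\mathcal U$ have size at least $\pi$. There is $\epsilon>0$ with the following property. Attach triangles along two of their sides, or fans along their bases, to edge paths of $X$. Assume that the turns of these paths at their interior vertices lie in $\mathcal T$, that no turn is used twice, and that the angles attached at these turns lie in $(\pi-\epsilon,\pi)$. Then the resulting complex is $\cato$, and the turns of $\mathcal U$ still have size at least $\pi$.
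\end{lem}

\begin{proof}
Choose $\epsilon<\pi/4$ so that every turn of $\mathcal T$ has size at least $\pi+\epsilon$, and so that distinct directions at a vertex which occur in $\mathcal T\cup\mathcal U$ are at least $2\epsilon$ apart. The link of a vertex gains some arcs attached at one end, which are irrelevant. It also gains arcs of length greater than $\pi-\epsilon$ spanning distinct turns of $\mathcal T$.

An embedded circle through exactly one spanning arc has length at least $(\pi-\epsilon)+(\pi+\epsilon)$. One through exactly two has length at least $2(\pi-\epsilon)+2\epsilon$, and one through three or more has length greater than $2\pi$. The link of an apex is a line. The new complex is simply connected, so it is $\cato$ by the link condition \cite[II.5.2--5.4]{BH}. Finally, a path that joins the two directions of a turn in $\mathcal U$ and uses a spanning arc has length at least $(\pi-\epsilon)+2\epsilon$.
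\end{proof}

Away from the vertices, links gain only arcs of length $\pi$. So any finite collection of periodic lines which make no turn of $\mathcal T$ can be kept geodesic, by putting their turns in $\mathcal U$.

Call a system \emph{prepared} if its lines are edge paths with a slack turn at every vertex, and no two of them share an edge. The next lemma is proved by a version of Birkhoff's curve shortening.

\begin{lem}\label{prepare}
Suppose that each line of a system $\mathcal L$ has a slack turn. Then finitely many orbits of triangles can be attached to $X$ so that the result is $\cato$ and contains a prepared system equivariantly in bijection with $\mathcal L$. Translation lengths along the new lines are at least half those along the old ones.
\end{lem}

\begin{proof}
Subdivide so that the lines are edge paths, each with a slack turn at a vertex. Call the present vertices \emph{even}, and add the midpoints of the edges of the lines as \emph{odd} vertices. Call the resulting edges \emph{old}. \emph{Mark} the slack turns that the lines make at even vertices. We proceed in rounds numbered $0,1,2,\dots$.

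In a round, consider for each marked turn the following short path through it. On each side it consists of the whole adjacent edge if that edge is old, and of half the edge otherwise. Attach a triangle along this path, with angle slightly less than $\pi$ at the turn. Divert every line that makes the turn along the third side of the triangle. For the next round, mark the turns of the diverted lines that involve a third side.

Two diversions of one line could overlap only in an old edge marked at both ends. This does not happen, because in round $j$ the marked turns involving old edges lie at vertices of the parity of $j$. To see this by induction, note that an edge which is not old is marked at both ends and disappears from the line entirely. A third side can therefore meet an old edge only at the far end of an old edge that has just been bypassed.

Apply Lemma~\ref{attach}, with $\mathcal T$ the marked turns and $\mathcal U$ the other turns of the lines, including those at the new midpoints. The complex remains $\cato$. In the link at an end of a third side, the direction of that side is the free end of an arc of positive length, attached at the direction it replaces. So a turn involving a third side is strictly larger than some turn of $\mathcal U$. Hence the diverted lines are geodesic, and the marked turns are again slack. The lines remain distinct, since no two of the original lines are parallel.

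After round $0$ the runs of old edges have bounded length, and each later round shortens every run. Eventually no old edges remain and all turns are marked. From then on, two lines which share $j\ge1$ consecutive edges after a round shared $j+1$ before it. Overlaps are bounded, so after finitely many more rounds the system is prepared. Taking the angles close enough to $\pi$ in each round gives the bound on lengths.
\end{proof}

\subsection{Funnels}

Let $\mathcal L$ be a prepared system. By Lemma~\ref{attach}, for large $R$ we may attach a fan of radius $R$ to every line of $\mathcal L$ and obtain a $\cato$ complex $\hat X$. For each $\gamma\in\mathcal L$ choose a radius $r\le R/2$ and a discrete set $\Omega_\gamma\subset\R$ of angles, invariant under the stabilizer of $\gamma$ and with gaps less than $\pi$. The points $(r,\theta)$ with $\theta\in\Omega_\gamma$ are the vertices of a polygonal line, the \emph{rim}. Discard the part of the fan on the apex side of the rim, and call what remains a \emph{funnel}.

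At a vertex of the rim, the outward radial direction makes an angle greater than $\pi/2$ with both sides of the rim. The links at points of the rim are arcs, so the complex with funnels is $\cato$. The group $K$ acts on it geometrically, and the rims form a prepared system of disjoint lines. For fixed $\Omega_\gamma$, translation lengths along the rim are proportional to $r$. If $r=R/2$ and $\Omega_\gamma$ contains the angles of the vertices of $\gamma$, then they are at least half those along $\gamma$.

Let $\beta$ be a rim and $\alpha$ another line. A \emph{bridge} from $\beta$ to $\alpha$ is a geodesic that leaves a vertex of $\beta$ radially and meets $\alpha$ at angles at least $\pi/2$. If $\alpha$ is also a rim, we ask that it arrive radially at a vertex. The convex function $d(\cdot,\alpha)$ on $\beta$ has positive derivative in both directions at the foot of the bridge. So a bridge is the unique shortest path from $\beta$ to $\alpha$, and paths from $\beta$ to $\alpha$ whose lengths tend to the minimum converge to it.

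\begin{lem}\label{aim}
Suppose given finitely many pairs of distinct lines $(\gamma,\alpha)$, where $\gamma\in\mathcal L$ and $\alpha$ is either in $\mathcal L$ or a periodic line without slack turns. For large $R$, there are sets $\Omega_\gamma$ containing the angles of the vertices of $\gamma$ with the following property. For any choice of radii, each pair has a bridge from the rim of $\gamma$ to $\alpha$, or to the rim of $\alpha$ if $\alpha\in\mathcal L$.
\end{lem}

\begin{proof}
In $\hat X$ take the shortest path from $o_\gamma$ to $\alpha$, or to $o_\alpha$ if $\alpha\in\mathcal L$. Its length is at most $R+d_X(\gamma,\alpha)$, or $2R+d_X(\gamma,\alpha)$ respectively. Starting from an apex, it is radial until it reaches $X$, which takes length at least $R-1$. The rest of the path thus has length bounded independently of $R$. For large $R$, this part does not come within $R/2$ of any apex. Add to the sets $\Omega$ the orbits of the angles at which these paths leave their apexes. After truncation, what remains of each path is a bridge.
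\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Write $F=F_n$, let $\chi\colon G\to\Z$ be the projection with kernel $F$, and suppose that $f$ represents $\phi^k$. Then $G_0=\chi^{-1}(k\Z)$ is the fundamental group of the mapping torus of $f$. Let $t_v$ be the loop swept out by a vertex $v$ of $\Gamma$. For a linear edge $E$ from $v$ to $v'$ with $f(E)=Ew^d$, we have
\begin{equation}\label{relations}
\bar E\lambda_EE=w,\qquad \bar Et_vE=w^dt_{v'} .
\end{equation}
By induction on the order of the edges, $t_v$ commutes with all loops of $\Sigma$ based at $v$.

We need two structural lemmas, which are proved in Section~\ref{traintracks}. Subscripts on a group acting on a tree denote stabilizers.

\begin{lem}\label{blocks}
Let $K=G_\Delta$ be a linear piece with $\pi_1\Delta$ nonabelian, and let $K_0=K\cap G_0$. Then $K$ acts cocompactly on a bipartite tree, with black and white vertices, so that the following hold.
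\begin{enumerate}
\item[(a)] The stabilizer in $K_0$ of a black vertex $v$ is $F_v\times\langle t_v\rangle$, where $F_v\le F$ is finitely generated and nonabelian and $\chi(t_v)=k$. A white vertex $p$ has finite valence. Its stabilizer $H_p$ in $K_0$ is isomorphic to $\Z^2$ and fixes its neighbors.
\item[(b)] If $p,p'$ are distinct neighbors of $v$, then $H_p\cap H_{p'}=\langle t_v\rangle$. If $v,v'$ are distinct neighbors of $p$, then $t_v$ and $t_{v'}$ are linearly independent in $H_p$.
\item[(c)] If \eqref{system} has a solution, there is a $K$-equivariant choice of inner products on the spaces $H_p\otimes\R$ and of homomorphisms $h_v\colon K_v\to\R$, with $h_v(t_v)>0$, such that $h_v(g)=\langle g,t_v\rangle$ whenever $p$ is adjacent to $v$ and $g\in H_p$.
\end{enumerate}
\end{lem}

A \emph{thin splitting} of a subgroup $K\le G$ is a cocompact action on a tree, without inversions, with two properties. The edge stabilizers are infinite cyclic and meet $F$ trivially, and every $\Z^2$ subgroup of $K$ fixes a vertex.

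\begin{lem}\label{hierarchy}
There is a finite hierarchy of thin splittings that starts with $G$ and ends with infinite cyclic groups and conjugates of linear pieces.
\end{lem}

We shall carry a strong form of the conclusion up this hierarchy. Call $g\in K\setminus F$ \emph{tight} in $K$ if a nontrivial power of $g$ lies in a $\Z^2$ subgroup of $K$, and \emph{loose} otherwise. By the Flat Torus Theorem \cite[II.7.1]{BH}, an axis of a tight element in a geometric action has no slack turn.

Say that $K$ is \emph{flexible} if for every finite $S\subset K\setminus F$ there is a constant $C$ with the following property. For every $\Lambda$, the group $K$ acts freely and cocompactly on a $\cato$ complex of dimension at most $3$ in which
\begin{itemize}
\item each tight $g\in S$ has $\ell(g)\le C$, and
\item each loose $g\in S$ has $\ell(g)\ge\Lambda$ and an axis with a slack turn.
\end{itemize}
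In checking this we may replace elements of $S$ by powers and conjugates. An infinite cyclic group is flexible, since the turns of $\R$ have infinite size.

\begin{prop}\label{linear}
If \eqref{system} has a solution, then every linear piece is flexible.
\end{prop}

\begin{prop}\label{thin}
A subgroup of $G$ which has a thin splitting with flexible vertex stabilizers is flexible.
\end{prop}

Granting these four statements, we deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2) and (2) implies (3). Assume (3). We may take the space to be complete and the subgroup to be normal in $G_0$. The induced action of $G_0$ on a finite product of copies of the space is then proper and semi-simple \cite[II.6.8, II.6.9]{BH}.

The centralizer of $t_v$ preserves the splitting $\operatorname{Min}(t_v)=Y\times\R$ and acts on $\R$ by translations \cite[II.6.8]{BH}. For a loop $x$ of $\Sigma$ at $v$, let $\tau(x)$ be $2\ell(t_v)$ times its translation on $\R$. Put $\kappa(v)=\ell(t_v)^2$ and $A_w=\ell(w)^2>0$. Then $\tau$ is a cohomology class on $\Sigma$, the function $\kappa$ is constant along fixed edges, and
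\[
\ell(x^jt_v)^2=j^2\ell(x)^2+j\tau(x)+\kappa(v)\qquad(j\in\Z).
\]
By \eqref{relations}, $\lambda_E^jt_v$ is conjugate to $w^{j+d}t_{v'}$. Comparing coefficients of $j$ gives \eqref{system}, so (4) holds.

If (4) holds, then $G$ is flexible by Lemma~\ref{hierarchy} and Propositions~\ref{linear} and~\ref{thin}. Taking $S$ empty gives (1). The last sentence of the theorem was shown in Section~\ref{dimension}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{consequences} and~\ref{symmetric}]
A normal form for a power of $\phi$ can be computed (Section~\ref{traintracks}), and \eqref{system} is a linear feasibility problem with integer coefficients. This gives (a). A subgroup of a $\cato$ group acts properly by semi-simple isometries, and finitely generated special groups embed in finitely generated right-angled Artin groups \cite{HaW}. This gives (b). Corollary~\ref{symmetric} follows from (b) and Lyman's theorems.

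For (c), if $G$ is $\cato$ then so are its linear pieces, by Proposition~\ref{linear}. Conversely, different components of $\Gamma_1$ share no unknowns in \eqref{system}. The proof of Theorem~\ref{main} solves the equations belonging to $\Delta$ using only an action of $G_\Delta\cap G_0$. So if every linear piece is $\cato$, then (4) holds. If $n=3$ and growth is not at most linear, every $\Delta$ has rank at most two, and $G_\Delta$ is $\cato$ by \cite{BK}.
\end{proof}

\subsection{Linear Pieces}

\begin{proof}[Proof of Proposition~\ref{linear}]
Let $K=G_\Delta$. If $\pi_1\Delta$ is cyclic, then $K$ acts geometrically on a plane and all elements of $K\setminus F$ are tight, so $K$ is flexible. Otherwise let $T$ be the tree of Lemma~\ref{blocks}, and fix $S$. Passing to powers, we may assume that each elliptic element of $S$ lies in $K_0$ and fixes a black vertex. Such elements are tight. As before, all choices are equivariant.

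\emph{Step One: the blocks.} Let $v$ be black. The stabilizer $K_v$ normalizes the center $\langle t_v\rangle$ of $F_v\times\langle t_v\rangle$. Since $\chi(t_v)\ne0$, it centralizes $t_v$. The quotient $K_v/\langle t_v\rangle$ is virtually free, so it acts geometrically on a tree. For each neighbor $p$ of $v$, the group $H_p$ preserves a line $\gamma_p$ in this tree. These lines are distinct by Lemma~\ref{blocks}(b), so the stabilizer of $\gamma_p$ in $K_v$ is $K_v\cap K_p$.

Let $\mathcal L$ consist of the lines $\gamma_p$ and finitely many further orbits of lines. These are chosen so that each elliptic element of $S$ is, at some black vertex $v$, either a power of $t_v$ or a translation along a line of $\mathcal L$. Every turn in a tree is slack, so we may prepare $\mathcal L$ by Lemma~\ref{prepare}. Attach fans. Choose the sets of angles by Lemma~\ref{aim}, applied to the pairs $(\gamma_p,\gamma_{p'})$ for which $p,v,p'$ are consecutive on the axis of a conjugate of a hyperbolic element of $S$. There are finitely many orbits of such pairs.

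Now rescale the complex by a large factor $M$, and then truncate the fans at radii that do not depend on $M$. For $\gamma_p$, choose the radius so that each $g\in H_p$ translates the rim $\beta_p$ by the distance from $g$ to the line $\R t_v$ in $H_p\otimes\R$. For the other lines, use radius $1$. Call the resulting $2$-complex $Y_v$. A neighborhood of each rim is independent of $M$, while the lengths of the bridges tend to infinity with $M$.

The group $K_v$ acts geometrically on the \emph{block} $Y_v\times\R$, translating $\R$ by $h_v/\sqrt{h_v(t_v)}$. By Lemma~\ref{blocks}(c) and Pythagoras, each $g\in H_p$ translates the plane $\beta_p\times\R$ by $\|g\|$.

\emph{Step Two: gluing.} For a white vertex $p$, the group $K_p$ is torsion-free and virtually $\Z^2$, and it preserves the inner product on $H_p\otimes\R$. So it acts geometrically on a Euclidean plane $P_p$, with each $g\in H_p$ translating by $\|g\|$. By Bieberbach's theorem there is a $(K_v\cap K_p)$-equivariant affine map $\beta_p\times\R\to P_p$. It preserves lengths on a lattice, so it is an isometry. Choose these isometries independently of $M$, and use them to glue the blocks and planes in the pattern of $T$.

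The result $X$ is $\cato$, and the blocks are convex in it \cite[II.11.1--11.3]{BH}. Each plane lies in finitely many blocks, and the planes in one block are disjoint. Hence, after subdivision, $X$ is a locally finite $3$-complex on which $K$ acts freely and cocompactly. The translation lengths of the elliptic elements of $S$ do not depend on $M$.

\emph{Step Three: hyperbolic elements.} Let $g\in S$ have axis $\dots,v_i,p_i,v_{i+1},\dots$ in $T$. In $Y_{v_i}$ there is a bridge from a vertex $z_i$ of $\beta_{p_{i-1}}$ to a vertex $z_i'$ of $\beta_{p_i}$. The lines $z'_i\times\R$ and $z_{i+1}\times\R$ in $P_{p_i}$ have the directions of $t_{v_i}$ and $t_{v_{i+1}}$. By Lemma~\ref{blocks}(b) they cross at a point $x_i$. The segment $[x_{i-1},x_i]$ lies in the product of the bridge with $\R$. The difference in height between its ends is independent of $M$, so its slope tends to zero as $M\to\infty$.

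The link of $x_i$ is also independent of $M$. Let $\xi$ and $\xi'$ be the horizontal directions at $x_i$ along the two bridges. They are separated in the link by the circle of directions of $P_{p_i}$. If a direction $\omega$ on this circle makes an angle $\eta$ with the direction of $t_{v_i}$, then
\[
\cos\angle(\xi,\omega)=\sin\eta\,\cos\psi,
\]
where $\psi>\pi/2$ is an angle between the bridge and the rim. So $\angle(\xi,\omega)\ge\pi/2$, with equality only when $\omega$ is parallel to $t_{v_i}$. The same holds for $\xi'$ and $t_{v_{i+1}}$. The two equalities cannot hold together, so the turn $\{\xi,\xi'\}$ is slack.

For large $M$, then, the $g$-invariant path through the points $x_i$ makes a slack turn at each of them. It is therefore an axis of $g$. In particular $g$ is loose, and $\ell(g)\to\infty$ as $M\to\infty$.
\end{proof}

\subsection{Thin Splittings}

\begin{proof}[Proof of Proposition~\ref{thin}]
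Let $K$ act on the tree $T$, and fix $S$. Hyperbolic elements are loose. Passing to powers, we may assume that each tight element of $S$ is tight in some vertex stabilizer. For each loose elliptic $g\in S$, attach to $T$ an orbit of leaves with stabilizer $\langle g\rangle$. The splitting is still thin with flexible vertex stabilizers, and now $g$ fixes an edge.

\emph{Step One: necks.} An element $g\notin F$ has tight powers in at most one vertex stabilizer. Otherwise some $g^j$ would commute with nontrivial elements $x,y\in F$ fixing different vertices. Each of $x,y$ fixes only one vertex, so $xy$ would be hyperbolic. The group $\langle xy,g^j\rangle\cong\Z^2$ would then contradict thinness.

Say that an edge $e$ is tight or loose \emph{at} an endpoint $v$ according as a generator of $K_e$ is tight or loose in $K_v$. Declare two edges equivalent if they share a vertex at which both are loose and their stabilizers are commensurable. The classes of the equivalence relation so generated are subtrees, which we call \emph{necks}. A pair $(v,N)$, with $v$ a vertex of the neck $N$, is an \emph{end} of $N$. It is tight or loose like the edges of $N$ at $v$. By the previous paragraph a neck has at most one tight end. It has only one edge there, since no chain of equivalences passes through that vertex.

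We claim that $K_N\cap F=1$. A nontrivial $x\in K_N\cap F$ commensurates $K_e$ for $e\subset N$. Since conjugation preserves $\chi$, it commutes with a nontrivial element of $K_e$. The resulting $\Z^2$ fixes a vertex $v$, which is the only vertex fixed by $x$ and so lies in $N$. Then $(v,N)$ is tight and $x$ fixes the unique edge of $N$ at $v$, a contradiction. Thus $K_N$ is infinite cyclic. It contains each $K_e$ with finite index and has finitely many orbits of edges in $N$, so $N$ is finite.

The vertices of $T$ and the necks are the vertices of a bipartite tree $T'$, whose edges are the ends. The stabilizer of an end is $K_{v,N}=K_v\cap K_N$. Distinct loose ends at $v$ have incommensurable stabilizers.

\emph{Step Two: the space.} Call $\ell(g)/|\chi(g)|$ the \emph{speed} of $g\notin F$. For one vertex $v$ in each orbit, apply the flexibility of $K_v$ to a finite set. This set contains a generator of $K_{v,N}$ for each $K_v$-orbit of ends at $v$, together with conjugates of the tight elements of $S$ assigned to the orbit of $v$. Let $C$ be the largest of the resulting constants, and let $\Lambda\ge C$. Choose actions in which the generators of the loose ends have speed at least $16\Lambda$ and axes with slack turns.

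These axes form a system whose lines correspond bijectively to the loose ends at $v$. Prepare it. Then choose an axis $\alpha_{v,N}$ of $K_{v,N}$ for each tight end. Attach funnels to the prepared lines, with rim radius half the fan radius, keeping the tight axes geodesic. For a loose end, let $\alpha_{v,N}$ be the rim; its speed is at least $4\Lambda$. By Lemma~\ref{aim}, we may arrange the following. Whenever $N,v,N'$ are consecutive, in either order, on the $T'$-axis of a hyperbolic element of $S$ and $(v,N)$ is loose, there is a bridge from $\alpha_{v,N}$ to $\alpha_{v,N'}$. Call the resulting complex the \emph{core} $X_v$. It is fixed from now on.

If $N$ has a tight end, let $s_N\le C$ be the speed at that end. Otherwise let $s_N=\Lambda$. Let $L_N$ be a copy of $\R$ on which $K_N$ acts by the translations $s_N\chi$.

Attach a \emph{second} funnel to the rim $\alpha_{v,N}$ of each loose end, using a fan of very large radius $R$. The group $K_{v,N}$ shifts the angular coordinate of the fan by $\vartheta\chi$, where $\vartheta$ has order $1/R$ and $R\vartheta\ge4\Lambda$. Put the angle $0$ at a vertex of $\alpha_{v,N}$ chosen independently of $R$. Use the set of angles $\vartheta\Z$, and choose the radius $r$ so that the new rim has sides of length $s_N$. For large $R$ we have $r\le R/2$, and $r$ is comparable to $R$. Let $U_v$ be the core together with its second funnels.

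Glue the complexes $U_v$ to the lines $L_N$ equivariantly, in the pattern of $T'$. At a tight end, identify $\alpha_{v,N}$ with $L_N$. At a loose end, identify the second rim with $L_N$, taking its vertices to $s_N\Z$. Choose these identifications independently of $R$. We are gluing along convex lines, so the result $X$ is $\cato$ and each $U_v$ is convex in it. Necks are finite and have at most one tight end, and each second rim is disjoint from all other gluing lines in $U_v$. So $X$ is locally finite. It has dimension at most $3$, and $K$ acts on it freely and cocompactly.

The tight elements of $S$ still have length at most $C$. A loose elliptic $g\in S$ stabilizes a neck $N$ with no tight end. It has axis $L_N$ and length at least $\Lambda$. At a point of $s_N\Z$, the link is a union of arcs of length greater than $\pi$ joining the two directions of $L_N$. So this axis has a slack turn.

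\emph{Step Three: hyperbolic elements.} Let $N_0,v_1,N_1,\dots,v_m,N_m=gN_0$ be a period of the $T'$-axis of a hyperbolic $g\in S$. A period of an axis of $g$ in $X$ is a concatenation of segments $\sigma_i\subset U_{v_i}$ from $L_{N_{i-1}}$ to $L_{N_i}$. Let $d_i$ be the distance in $X_{v_i}$ between $\alpha_i^-=\alpha_{v_i,N_{i-1}}$ and $\alpha_i^+=\alpha_{v_i,N_i}$. For each of these two ends, let $D_i^{\pm}$ be $R-r$ if the end is loose and $0$ if it is tight. In what follows, $o(1)$ refers to $R\to\infty$.

On the two rims of a second funnel, the coordinate $\rho$ is $R-o(1)$ and $r-o(1)$. By the law of cosines, points on the two rims whose angles differ by $O(1/R)$ are at distance $R-r+o(1)$. Fix a shortest path from $\alpha_i^-$ to $\alpha_i^+$ in each core, and join these paths across the necks. At least one of the two ends used at each neck is loose. The mismatch in position along the neck is bounded, and can be absorbed in that funnel at a cost of $o(1)$. Hence
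\begin{equation}\label{upper}
\ell(g)\le\sum_{i=1}^m\,(D_i^-+d_i+D_i^+)+o(1).
\end{equation}

Cut $\sigma_i$ at its first point on $\alpha_i^-$ and its last point on $\alpha_i^+$. Since $\rho$ is $1$-Lipschitz, the two outer parts have lengths at least $D_i^{\pm}-o(1)$. In particular $\ell(g)\to\infty$. By \eqref{upper} the middle parts have bounded length, so they stay within a bounded distance of the cores. There, radial projection of the second funnels to the core is $(1+o(1))$-Lipschitz. So the middle part of $\sigma_i$ has length at least $d_i-o(1)$. Comparing with \eqref{upper}, each of the three parts of $\sigma_i$ attains its lower bound up to $o(1)$.

Choose $i$ such that one of the two ends at $v_i$ is loose. By symmetry we may assume it is $(v_i,N_{i-1})$. The projection of the middle part of $\sigma_i$ converges to the bridge from $\alpha_i^-$ to $\alpha_i^+$, which starts at a vertex $z$ of $\alpha_i^-$. Let $y$ be the first point of $\sigma_i$ on $\alpha_i^-$, so $y\to z$. Fix a small $\delta>0$, and let $y^-$ and $y^+$ be the points of $\sigma_i$ at distance $\delta$ before and after $y$.

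The point $y^+$ converges to the point of the bridge at distance $\delta$ from $z$. The first part of $\sigma_i$ has length $R-r+o(1)$, so $\rho(y^-)\le R-\delta+o(1)$. Since $y^-$ is within $\delta+o(1)$ of $z$, it lies within $o(1)$ of the point at distance $\delta$ from $z$ on the leg of the second fan through $z$.

A ball about $z$ of fixed radius is a Euclidean cone over a circle, formed by the first and second funnels. The leg makes an angle $\pi/2-o(1)$ with each side of $\alpha_i^-$. The bridge makes a fixed angle greater than $\pi/2$ with each side. So for large $R$, both arcs of the circle between the directions of $y^-$ and $y^+$ are longer than $\pi$. The geodesic $[y^-,y^+]\subset\sigma_i$ therefore passes through $z$ and makes a slack turn there.

Taking $R$ large enough for all hyperbolic elements of $S$ completes the proof.
\end{proof}

\subsection{Train Track Maps}\label{traintracks}

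It remains to produce normal forms and to prove Lemmas~\ref{blocks} and~\ref{hierarchy}. We use two results from the literature.

First, every outer automorphism has a power represented by a completely split relative train track map, or CT \cite[Theorem 4.28]{FH11}. The power and the CT can be computed \cite[Corollary 3.14 and Theorem 1.1]{FH18}. In polynomial growth, a CT is a normal form. Indeed, every stratum is a single edge as in (N1) \cite[Lemma 4.21]{FH11}, and (N2) follows from the axioms (Linear Edges) and (NEG Nielsen Paths). For (N3), the periodic conjugacy classes are those carried by $\Sigma$, which is the graph $\hat S(f)$ of \cite[\S9.2]{FH18} up to subdivision and isolated vertices.

Second, suppose that an outer automorphism preserves a free factor system, possibly permuting its members. Then it has a relative train track representative in which that system is realized by a filtration element \cite[Lemma 2.6.7]{BFH}.

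The tree in Lemma~\ref{blocks} is essentially the Dehn twist tree of Cohen and Lustig \cite{CL}, in the canonical form found by Andrew and Martino \cite{AM}. We derive it from the normal form in order to keep track of \eqref{system}.

\begin{proof}[Proof of Lemma~\ref{blocks}]
The group $K_0$ is the fundamental group of the mapping torus of $f|_\Delta$. In the standard presentation of its fundamental groupoid, adjoin the loops $\lambda_E=Ew_E\bar E$ as generators, in order. The relations then say that $t$ commutes with $\Sigma$ and that \eqref{relations} holds. This exhibits $K_0$ as the fundamental group of a bipartite graph of groups, as follows.

Each component $\Sigma_i$ of $\Sigma$ arising from $\Delta$ gives a black vertex with group $\pi_1\Sigma_i\times\langle t\rangle$. Each twistor $w$ in $\Delta$, based at $v'$, gives a white vertex with group $\langle w,t_{v'}\rangle\cong\Z^2$. This white vertex is joined by inclusion to the component containing $w$. For each linear edge $E$ with twistor $w$, it is also joined via \eqref{relations} to the component containing $\lambda_E$. Every edge group is the whole white vertex group. Let $T_1$ be the Bass--Serre tree.

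The twistors and the loops $\lambda_E$ lying in $\Sigma_i$ are root-free, and no two are conjugate in $\pi_1\Sigma_i$ up to inversion. This follows from (N2) and the fact that $w_E$ does not cross $\lambda_E$. The neighbors of a white vertex contribute the central elements $t_{v'}$ and $w^{d_E}t_{v'}$, and the exponents $d_E$ are distinct and nonzero. So (b) holds in $T_1$.

A black vertex with abelian stabilizer is a leaf of $T_1$. Remove these vertices, and then remove the white vertices with at most one remaining neighbor. As $\pi_1\Delta$ is nonabelian, a nonempty subtree $T$ remains. It satisfies (a) and (b).

To extend the action to $K$, we describe $T$ algebraically. By (b), a nontrivial element of $K_0$ cannot fix a path with two interior black vertices, so its fixed set is bounded. Consider a subgroup isomorphic to $F_j\times\Z$ with $j\ge2$. Its center cannot be hyperbolic, since then the subgroup would act faithfully on a line. So it preserves the bounded fixed set of its center and fixes a vertex, which must be black. Thus the black stabilizers are exactly the maximal subgroups of this form. By (b), the white stabilizers are exactly the rank two intersections of distinct black stabilizers. Distinct vertices have distinct stabilizers, and adjacency is inclusion. Hence conjugation by $K$, which normalizes $K_0$, defines an action on $T$ extending that of $K_0$.

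For (c), take a solution of \eqref{system}. Adding a large constant to $\kappa$, we may assume that $\kappa>0$ and that each of the forms
\[
\|xw+yt_{v'}\|^2=A_wx^2+\tau(w)xy+\kappa(v')y^2
\]
is positive definite. On $\pi_1(\Sigma,v)\times\langle t_v\rangle$, put $h_v(gt_v^j)=\tau(g)/2+j\kappa(v)$. The condition in (c) holds by definition on the edges given by inclusion. On the edge given by $E$, it reads
\[
\tau(\lambda_E)/2=\langle w,\,dw+t_{v'}\rangle,\qquad \kappa(v)=\|dw+t_{v'}\|^2,
\]
and these are the equations of \eqref{system}. We thus have $K_0$-equivariant data on $T$, with $h_v$ defined on $K_v\cap K_0$.

The set of all such data is convex, and the finite group $K/K_0$ acts linearly on it. Averaging gives $K$-equivariant data. Finally, a homomorphism $K_v\cap K_0\to\R$ that is invariant under conjugation by $K_v$ extends uniquely to $K_v$, by transfer.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hierarchy}]
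Let $\mathcal F$ be the free factor system determined by $\Gamma_1$. By (N3) it carries all periodic conjugacy classes. We claim that it is the smallest free factor system to do so, and hence that $\phi$ preserves it.

Take an action of $F$ on a tree with trivial edge stabilizers in which all periodic classes are elliptic. Then each $\pi_1\Sigma_i$ is elliptic. In the tree $T_1$ associated to a noncontractible component $\Delta$, the stabilizers in $F$ of black vertices at distance two share a nontrivial element. So all these stabilizers fix the same unique vertex. They are permuted by $\pi_1\Delta$, which therefore fixes that vertex too. This proves the claim.

If $\mathcal F=\{[F]\}$, then $G$ is a linear piece. Otherwise, choose a relative train track map for $\phi$ itself, on a core graph, in which a filtration element realizes $\mathcal F$. The top stratum lies outside this filtration element. It is not a zero stratum, since the map is surjective. It is not exponentially growing, since $\phi$ has polynomial growth. So its transition matrix is a permutation matrix.

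In the universal cover, collapse each component of the preimage of the lower strata. Every lift of the map induces an automorphism of the resulting tree, and so $G$ acts on this tree. Subdivide to remove inversions. The group $F$ acts with finitely many orbits of edges and trivial edge stabilizers, so the edge stabilizers in $G$ are infinite cyclic. A $\Z^2$ subgroup contains a nontrivial element of $F$ whose conjugacy class is periodic. This element is carried by $\mathcal F$, so it fixes a unique vertex, and the whole $\Z^2$ fixes that vertex. The splitting is therefore thin.

Each vertex stabilizer has the form $F_v\rtimes\Z$, where $F_v$ is a free factor of smaller rank and the monodromy is polynomially-growing. If $F_v$ is trivial, the stabilizer is infinite cyclic. If not, the stabilizer is the normalizer of $F_v$. In that case the conjugates of members of $\mathcal F$ that lie in $F_v$ determine an invariant free factor system of $F_v$, which carries all its periodic classes. We repeat the argument with this system. The rank drops each time, and the process stops at infinite cyclic groups and at normalizers of members of $\mathcal F$. The latter are the conjugates of the linear pieces.
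\end{proof}

\end{document}
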